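\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HF}{\mathbf{H}\mathfrak{F}}
\DeclareMathOperator{\F}{\mathcal{F}}
\DeclareMathOperator{\FP}{\mathcal{FP}}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Oligomorphic actions without Thompson's group]{Oligomorphic actions with stabilisers of type $\F_\infty$, without Thompson's group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a torsion-free group of type $\F_\infty$ that contains no copy of Thompson's group $F$ and acts faithfully and highly transitively on an infinite set, with the pointwise stabiliser of every finite subset isomorphic to the group itself. This answers a question of Fournier-Facio, Kropholler, Lyman and Zaremsky. More generally, every group with solvable word problem embeds in a group of type $\F_\infty$ with such an action, which has torsion, or contains $F$, only if the given group does. This strengthens the permutational form of the Boone--Higman conjecture. For arbitrary countable groups the same holds with type $\FP_\infty$.
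\end{abstract}

\maketitle

\section{Introduction}

An action of a group $G$ on an infinite set $S$ is \emph{oligomorphic} if $G$ has finitely many orbits on each $S^n$. It is \emph{highly transitive} if, for each $n$, the $n$-tuples of distinct points form a single orbit. Fournier-Facio, Kropholler, Lyman and Zaremsky proved that in an oligomorphic action of a group from Kropholler's class $\HF$, some non-empty finite subset has a stabiliser that is not of type $\FP_\infty$ \cite[Theorem~1.1]{FKLZ}. This applies to all countable linear groups and all groups of finite cohomological dimension.

Thompson's group $F$, acting on the dyadic rationals in $(0,1)$, escapes this conclusion, as do many of its relatives. The same authors asked whether every group that escapes it must contain $F$ \cite[Question~2.4]{FKLZ}. Our main result shows that it need not.

\begin{theorem}\label{thm:example}
There is a torsion-free group $G$ of type $\F_\infty$, containing no copy of $F$, that acts faithfully and highly transitively on an infinite set in such a way that the pointwise stabiliser of every finite subset is isomorphic to $G$. Moreover, every finitely presented subgroup of $[G,G]$ has finite cohomological dimension.
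\end{theorem}

Here \emph{type $\FP_\infty$} means that $\Z$ has a resolution by finitely generated projective $\Z G$-modules. \emph{Type $\F_\infty$} means that $G$ has a classifying space with finite skeleta, or equivalently that it is finitely presented and of type $\FP_\infty$. Both pass to finite index overgroups, so the setwise stabilisers in Theorem~\ref{thm:example} are also of type $\F_\infty$. As pointed out in \cite[Subsection~2.1]{FKLZ}, such a group has infinite cohomological dimension, and is therefore also an example of the kind requested by Witzel.

Theorem~\ref{thm:example} is the case $A=1$ of an embedding theorem. We say that a countable group has solvable word problem if it does so with respect to some finite or infinite sequence of generators.

\begin{theorem}\label{thm:main}
Let $A$ be a countable group. There is a group $G=E\rtimes\Z$ with $A\le E$, acting faithfully and highly transitively on a countably infinite set $S$, such that:
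\begin{enumerate}
\item $G$ is of type $\FP_\infty$, and the pointwise stabiliser of every finite subset of $S$ is isomorphic to $G$.
\item If $A$ has solvable word problem, then $G$ is of type $\F_\infty$.
\item If $A$ is torsion-free, or does not contain $F$, then the same is true of $G$. If $A$ has finite cohomological dimension, or lies in $\HF$, then the same is true of every finitely presented subgroup of $E$.
\end{enumerate}
\end{theorem}

\medskip

\textbf{Permutational wreath products.} For $B$ and $S$ infinite and $G$ in $\HF$, the wreath product $B\wr_S G$ is never of type $\FP_\infty$ \cite[Theorem~1.2]{FKLZ}. The absence of $F$ is no obstruction here either.

\begin{corollary}\label{cor:wreath}
Let $G$ act on $S$ as in Theorem~\ref{thm:example}. If $B$ is of type $\F_\infty$ and does not contain $F$, then the same holds for $B\wr_S G$.
\end{corollary}

\medskip

\textbf{Connections to the Boone--Higman conjecture.} A faithful oligomorphic action of $G$ on $S$ is of \emph{type $(\mathrm A_\infty)$} if $G$ and all stabilisers of finite subsets are of type $\F_\infty$. In that case the twisted Brin--Thompson group $SV_G$ is a simple group of type $\F_\infty$ containing $G$ \cite[Theorem~D]{BZ}. OpenAI recently proved the Boone--Higman conjecture \cite{OAI1}, and showed that every finitely generated group with solvable word problem embeds in a group with an action of type $(\mathrm A_\infty)$ \cite{OAI2}. The acting group there is an ascending HNN extension of a group of elementary matrices, so it has torsion, and the statement gives no control on its subgroups. Theorem~\ref{thm:main} gives a different proof, which uses no rings, and a sharper conclusion.

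\begin{corollary}\label{cor:BH}
A finitely generated group embeds in a group that has an action of type $(\mathrm A_\infty)$ and does not contain $F$ if and only if it has solvable word problem and does not contain $F$. The same holds with ``is torsion-free'' in place of, or in addition to, ``does not contain $F$''.
\end{corollary}

The embedding of countable groups in groups of type $\FP_\infty$, with no action or subgroup control, is \cite[Theorem~D]{BM}; see also \cite{OAI3}.

\medskip

\textbf{The construction.} The group $G$ is an ascending HNN extension of a $3$-generated group $W$, which is isomorphic to a group built out of copies of $W$. Several ideas come from earlier work. Proposition~\ref{prop:FP} is a variant of the ascending torus theorem of \cite{OAI2,OAI3}, whose K\"unneth argument goes back to \cite{BDH}. Acting on a direct limit, and resolving a self-reference by the recursion theorem and an induction on length, also appear in \cite{OAI2}. Proposition~\ref{prop:action} is close in spirit to the shift-similar groups of \cite{MZ}, and we use Higman's rope trick \cite{Higman}.

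There are two new ingredients. First, we replace the systems of idempotents in \cite{OAI2,OAI3} by a flow on a graph of large girth. The resulting complex of groups is negatively curved, which controls both its subgroups and its word problem. Second, a finitely presented group commits to infinitely many relations at once, and those that force high transitivity depend on the word problem of the group being built. We disguise each of these relations so that it is harmless in any approximation that is too coarse to verify it (Lemma~\ref{lem:guard}). This lets us obtain $W$ as a limit of marked groups.

\section{Ascending HNN extensions}

In this section $W$ is a finitely generated group, $f\colon W\to W$ is an injective endomorphism, and
\[
G=\langle W,t\mid twt^{-1}=f(w)\text{ for } w\in W\rangle=E\rtimes\langle t\rangle,\qquad E=\bigcup_{n\ge0}t^{-n}Wt^n.
\]
Every element of $G$ has the form $t^{-n}wt^m$ with $m,n\ge0$. We give one criterion for finiteness and one for high transitivity.

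\subsection{Finiteness}

Fix a finite connected oriented graph $\Theta$ of girth at least $12$, with two incoming and two outgoing edges at each vertex. The Cayley graph of a suitable finite quotient of the free group of rank two will do.

For a vertex $v$, let $I_v$ be the set of four pairs consisting of an incoming and an outgoing edge at $v$. For an edge $\varepsilon$ at $v$, let $I_{v,\varepsilon}\subset I_v$ be the set of pairs involving $\varepsilon$. Now choose one vertex $v_0$ and one incoming edge $\varepsilon_0$ at $v_0$, and add a new element $*$ to both $I_{v_0}$ and $I_{v_0,\varepsilon_0}$. At every vertex $v$:
\begin{itemize}
\item the two incoming sets $I_{v,\varepsilon}$ partition $I_v$, and the two outgoing ones partition $I_v\setminus\{*\}$;
\item none of the four sets $I_{v,\varepsilon}$ contains another.
\end{itemize}

\begin{definition}
Let $W_v=W^{I_v}$, and let $\delta_{v,\varepsilon}(w)\in W_v$ have coordinates $w$ on $I_{v,\varepsilon}$ and $1$ elsewhere. The group $K(W)$ is the free product of the $W_v$ modulo the relations $\delta_{v,\varepsilon}(w)=\delta_{v',\varepsilon}(w)$, for $w\in W$ and $\varepsilon$ an edge with ends $v,v'$. We write $\delta_\varepsilon(w)$ for this common element, and $\iota\colon W\to K(W)$ for the inclusion of the coordinate $*$.
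\end{definition}

\begin{proposition}\label{prop:FP}
If $f=\varphi\circ\iota$ for some homomorphism $\varphi\colon K(W)\to W$, then $G$ is of type $\FP_\infty$.
\end{proposition}

\begin{proof}
Fix a word metric on $W$. For $r\ge1$, let $B_r$ be the simplicial set of tuples in $W$ of diameter at most $r$, based at $1$. It is connected, and $W$ acts freely with finitely many orbits in each dimension. Call an endomorphism $g$ of $W$ \emph{$n$-null} if for every $r$ there is $r'$ such that $g_*\colon H_i(B_r)\to H_i(B_{r'})$ is zero for $1\le i\le n$. We claim that if $g$ is $(n-1)$-null, then $fg^2$ is $n$-null.

Let $N_r\le H_n(B_r\times B_r)$ be the common kernel of the two projections. The K\"unneth formula gives a natural exact sequence
\[
0\to\bigoplus_{i+j=n}H_i(B_r)\otimes H_j(B_r)\to N_r\to\bigoplus_{i+j=n-1}\operatorname{Tor}(H_i(B_r),H_j(B_r))\to0,
\]
with $i,j\ge1$. After enlarging $r$, the map $g\times g$ is zero on the outer terms. So after enlarging $r$ twice, $g^2\times g^2$ kills $N_r$.

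For $x\in H_n(B_r)$, the diagonal image of $x$ minus its images in the two factors lies in $N_r$. For an endomorphism $\alpha$ of $W$, write $[\alpha]=(\alpha g^2)_*x$. If $\alpha$ and $\beta$ have commuting images, then applying the homomorphism $(w,w')\mapsto\alpha(w)\beta(w')$ shows that their pointwise product satisfies
\[
[\alpha\cdot\beta]=[\alpha]+[\beta]
\]
in $H_n(B_{r'})$, for some $r'$ independent of $x$.

Let $\varphi_{v,i}$ be the restriction of $\varphi$ to the coordinate $i\in I_v$. For $r'$ large and independent of $x$, we obtain $[\varphi\delta_\varepsilon]=\sum_{i\in I_{v,\varepsilon}}[\varphi_{v,i}]$ for each edge $\varepsilon$ and each of its ends $v$. Sum over all edges, first using their heads and then using their tails:
\[
\sum_{v,i}[\varphi_{v,i}]=\sum_\varepsilon[\varphi\delta_\varepsilon]=\sum_{v,i}[\varphi_{v,i}]-[f].
\]
Thus $[f]=0$, proving the claim. The identity is $0$-null, so for each $n$ some power of $f$ is $n$-null.

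Since $G$ is finitely generated, it suffices by the Bieri--Eckmann criterion \cite[Proposition~1.2]{BE} to show that $H_n(G;M)=0$ for all $n\ge1$ and every direct product $M=\prod\Z G$. There is an exact Mayer--Vietoris sequence
\[
H_n(W;M)\xrightarrow{1-T}H_n(W;M)\to H_n(G;M)\to H_{n-1}(W;M)\xrightarrow{1-T}H_{n-1}(W;M),
\]
where $T$ is induced by $m\otimes x\mapsto mt^{-1}\otimes f_*x$. The union of the $B_r$ is contractible, and their chain modules are finitely generated and free. Hence
\[
H_n(W;M)=\varinjlim_r\prod\bigl(\Z G\otimes_{\Z W}H_n(B_r)\bigr).
\]
For $n\ge1$ the map $T$ is therefore nilpotent, and $1-T$ is invertible. For $n=0$ this group is $\prod\Z[G/W]$, and $1-T$ is injective on each factor because $T$ lowers the exponent sum of $t$. The result follows.
\end{proof}

\subsection{High transitivity}

\begin{proposition}\label{prop:action}
Let $W$ act transitively on a set $X$, and let $H$ be the stabiliser of $z\in X$. Suppose that there are $\tau\in W$ and an injection $j\colon X\to X\setminus\{z\}$ such that:
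\begin{itemize}
\item $j(wx)=f(w)j(x)$ for all $w\in W$ and $x\in X$;
\item $f(W)$ is contained in $H$ and acts faithfully on $X$;
\item $\tau$ centralises $f(H)$, sends $j(z)$ to $z$, and fixes $j(x)$ for all $x\ne z$.
\end{itemize}
Then $G$ acts faithfully and highly transitively on a countably infinite set, and the pointwise stabiliser of every finite subset is isomorphic to $G$.
\end{proposition}

\begin{proof}
Let $S=\bigcup_n t^{-n}X$ be the direct limit of $X\xrightarrow{j}X\xrightarrow{j}\cdots$. It is infinite, as $j$ is not surjective. The group $G$ acts transitively on $S$, with $t|_X=j$ and $w\,t^{-n}x=t^{-n}f^n(w)x$.

Set $t_1=\tau t$. Then $t_1$ fixes $z$, agrees with $j$ on $X\setminus\{z\}$, and satisfies $t_1ht_1^{-1}=f(h)$ for $h\in H$. Since $t_1Wt_1^{-1}\le W$, every element of $G$ has the form $t_1^{-n}wt_1^m$, and this fixes $z$ exactly when $w\in H$. As $t_1Ht_1^{-1}\le f(W)\le H$, we get $G_z=\langle f(W),t_1\rangle$. So $w\mapsto f(w)$, $t\mapsto t_1$ defines a surjection $\theta\colon G\to G_z$. It is injective: if $t_1^{-n}f(w)t_1^m=1$, then $m=n$ and $w=1$.

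Define $\eta(t^{-n}x)=t_1^{-n}j(x)$. This is well defined because $t_1j(x)=j(j(x))$. It is injective, and the formulas above give $\eta(gy)=\theta(g)\eta(y)$ for $g\in W\cup\{t\}$ and $y\in S$. Its image is $S\setminus\{z\}$, since $S=\bigcup_n t_1^{-n}X$ and $t_1(X\setminus\{z\})\subset j(X)$. Thus the action of $G_z$ on $S\setminus\{z\}$ is isomorphic to the action of $G$ on $S$. High transitivity and the statement on stabilisers follow by induction.

Finally, $E$ is an increasing union of conjugates of $f(W)$, so it acts faithfully. Hence the kernel of the action centralises $E$. If this kernel were non-trivial, then by inverting and conjugating we would find in it an element $wt^k$ with $k>0$. This would give $W=wf^k(W)w^{-1}$, contradicting $f(W)\le H\ne W$.
\end{proof}

\section{Subgroups and word problems}

We now study the two constructions from which $W$ will be built. For each, the word problem reduces to that of the input group using only words of linearly bounded length.

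\subsection{The group $K(W)$}

Take the cone on the barycentric subdivision of $\Theta$. Assign $W_v$ to the vertex $v$, assign $W$ to each midpoint and half-edge of $\Theta$, and assign the trivial group to the simplices containing the apex. With the maps $\delta_{v,\varepsilon}$, this is a simple complex of groups with direct limit $K(W)$. Make each triangle hyperbolic, with angles $\pi/7$ at the apex, $\pi/2$ at the midpoint, and $\pi/3$ at the vertex of $\Theta$.

In the local developments, the link of the apex has girth at least $24$, and the link of a midpoint is a complete bipartite graph. The link of $v$ is the incidence graph of the elements of $W_v$ and the cosets of the four subgroups $\delta_{v,\varepsilon}(W)$. These subgroups intersect pairwise trivially, so this link has girth at least $6$. Hence every embedded loop in a link has length at least $2\pi$.

By \cite[Theorem~II.12.28]{BH}, the groups $W_v$ embed in $K(W)$, and $K(W)$ acts on a CAT$(-1)$ complex $\mathcal Z$, with the cone as strict fundamental domain and the assigned groups as stabilisers. Let $\mathcal Y\subset\mathcal Z$ be the union of the translates of $\Theta$. This is a graph whose vertices are the cosets $gW_v$ and whose edges are the cosets $g\delta_\varepsilon(W)$.

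\begin{lemma}\label{lem:shell}
Every closed edge path in $\mathcal Y$ of positive length without backtracking has a subpath that lies in a translate $h\Theta$ and is not a geodesic of $h\Theta$.
\end{lemma}

\begin{proof}
Passing to a subpath, we may assume that the path is an embedded cycle. It bounds a reduced disc diagram in $\mathcal Z$, in which all apex vertices are interior. Delete these and the edges meeting them. The disc is now divided into regions, each bounded by at least $24$ half-edges of a single translate of $\Theta$. Interior vertices other than midpoints have degree at least $3$, by the girth of their links. So an interior arc between branch points has at most two half-edges, and we have a $(3,6)$ map.

If there is only one region, we are done. Otherwise, by \cite[Theorem~V.4.3]{LS}, there are two regions each bounded by one boundary arc and at most three interior arcs. One of these boundary arcs does not have the base point in its interior. After trimming at most two half-edges, it is a path of at least $8$ edges in some $h\Theta$, whose ends are at distance at most $4$ in $h\Theta$.
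\end{proof}

Given a finite generating set of $W$, we generate $K(W)$ by its copies in all the coordinates.

\begin{lemma}\label{lem:K}
Given a vertex $v$ and a word of length $n$ in the generators of $K(W)$, one can decide whether the word lies in $W_v$, and if so write each coordinate as a word of length at most $n$. The only information used about $W$ is which words of length at most $3n$ are trivial.
\end{lemma}

\begin{proof}
Represent elements of the vertex groups by tuples of words, and let $\|g\|$ be the largest length of an entry of $g$. A \emph{labelled loop} is a closed edge path $\varepsilon_1,\dots,\varepsilon_k$ in $\Theta$ based at $v$, with labels $g_0,\dots,g_k$ in the groups of the successive vertices. Its \emph{value} is $g_0\cdots g_k$ and its \emph{weight} is $\sum\|g_i\|$. The given word is the value of a labelled loop of weight at most $n$. We apply two moves, which preserve the value, decrease $k$, and do not increase the weight.

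First, suppose that $\varepsilon_{i+1}$ retraces $\varepsilon_i$ and $g_i=\delta_{\varepsilon_i}(w)$. Delete both edges and use the label $g_{i-1}\delta_{\varepsilon_i}(w)g_{i+1}$, taking for $w$ an entry of $g_i$.

Second, suppose that $\varepsilon_a,\dots,\varepsilon_b$ has no backtracking, is not a geodesic of $\Theta$, and that there are $w_a,\dots,w_b\in W$ with
\begin{equation}\label{eq:run}
g_i=\delta_{\varepsilon_i}(w_i)\,\delta_{\varepsilon_{i+1}}(w_{i+1})^{-1}\qquad(a\le i<b).
\end{equation}
Replace this subpath by a geodesic with trivial labels, replace $g_{a-1}$ by $g_{a-1}\delta_{\varepsilon_a}(w_a)$, and replace $g_b$ by $\delta_{\varepsilon_b}(w_b)^{-1}g_b$. (Multiply these two labels if the geodesic is a point.) None of the four index sets at a vertex contains another, so $w_i$ and $w_{i+1}^{-1}$ can be read off as entries of $g_i$. In particular $|w_a|\le\|g_a\|$ and $|w_b|\le\|g_{b-1}\|$. The girth of $\Theta$ forces $a<b-1$, so the weight does not increase.

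Whether a move applies can be tested using words of length at most $3n$. Continue until none does. The loop lifts to a path in $\mathcal Y$ with $i$th edge $g_0\cdots g_{i-1}\delta_{\varepsilon_i}(W)$, and this path is closed exactly when the value lies in $W_v$. A backtrack in the lift would permit the first move. If the edges numbered $a,\dots,b$ lie in $h\Theta$, then $h=g_0\cdots g_{i-1}\delta_{\varepsilon_i}(w_i)$ for suitable $w_i$, which gives \eqref{eq:run}. By Lemma~\ref{lem:shell}, the value therefore lies in $W_v$ if and only if $k=0$. In that case it equals $g_0$, and $\|g_0\|\le n$.
\end{proof}

\subsection{The rope trick}

Let $J$ be a finitely generated group with solvable word problem, and let $L\le J$ be generated by a finite or infinite sequence $(l_i)$. Call this sequence \emph{$\lambda$-efficient} if there is an algorithm that decides whether a word of length $n$ in $J$ lies in $L$, and if so rewrites it as a word of length at most $\lambda n$ in the $l_i$.

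Let $C$ be a group with a sequence of generators $(c_i)$. Suppose that there is a homomorphism $\psi\colon L\to C$ with $\psi(l_i)=c_i$ for each generator $c_i$, and $\psi(l_i)=1$ for any remaining $l_i$. Form the HNN extension
\[
R(J,L,C)=\langle J\times C,\ s\mid sls^{-1}=l\psi(l)\text{ for }l\in L\rangle.
\]
Since $c_i=l_i^{-1}sl_is^{-1}$, it is generated by $s$ and the generators of $J$. We always use this generating set.

\begin{lemma}\label{lem:rope}
Suppose that $(l_i)$ is $\lambda$-efficient. Given a word of length $n$ in $R(J,L,C)$, one can decide whether it lies in $C$, and if so rewrite it as a word of length at most $\lambda n$ in the $c_i$. The only information used about $C$ is which words of length at most $2\lambda n$ are trivial.
\end{lemma}

\begin{proof}
Perform Britton reductions. At each stage the surviving letters $s^{\pm1}$ cut the original word into blocks. We represent a block of length $k$ by $(x,c)\in J\times C$, where $x$ is the block with the letters $s^{\pm1}$ deleted and $c$ is a word of length at most $\lambda k$. Initially $c$ is empty.

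The expression $s(x,c)s^{-1}$ reduces if $x\in L$ and $c=1$, and becomes $(x,\psi(x))$. The expression $s^{-1}(x,c)s$ reduces if $x\in L$ and $c=\psi(x)$, and becomes $(x,1)$. Since $|\psi(x)|\le\lambda k$, these tests use words of length at most $2\lambda k$, and the bound on $c$ persists when blocks are merged. By Britton's lemma, the word lies in $C$ if and only if we end with a single block, in which $x=1$.
\end{proof}

\begin{example}\label{ex:free}
In the free group $\Fr(a,b)$, the elements $l_i=b^ia^qb^{-i}$, for $q\ge1$ fixed, freely generate a subgroup. A reduced word of length $k$ in them has $qk$ letters $a^{\pm1}$ after free reduction. So the sequence $(l_i)_{i\ge1}$ and its initial segments are $(1/q)$-efficient, and $\psi$ exists for every $C$. Thus every countable group $C$ embeds in a $3$-generated group $R(\Fr(a,b),L,C)$, which has solvable word problem if $C$ does.
\end{example}

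\subsection{Subgroups}

Let $\mathcal P$ denote any one of the following properties: being torsion-free, not containing $F$, having finite cohomological dimension, lying in $\HF$. All four pass to subgroups, and the third implies the others.

\begin{lemma}\label{lem:P}
The property $\mathcal P$ is preserved by finite direct products, by HNN extensions, and by passing from $W$ to $K(W)$.
\end{lemma}

\begin{proof}
In the last two cases the new group acts cocompactly and without inversions on a tree or on $\mathcal Z$, and the vertex stabilisers are finite direct powers of the old group. The statement is then standard, except for the property of not containing $F$. Recall that $F$ is $2$-generated, that $[F,F]$ contains a copy of $F\times F$, and that every non-trivial normal subgroup of $F$ contains $[F,F]$ \cite{CFP}. The last fact shows that if $F$ embeds in a product of two groups, then it embeds in one of them.

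It remains to show that if a product $F_1\times F_2$ of two copies of $F$ acts on a tree or on $\mathcal Z$ as above, then some copy of $F$ fixes a point. Every element is elliptic or hyperbolic \cite{Bridson}. If $F_1$ has a hyperbolic element, then $F_2$ acts by translations on its unique axis, and $[F_2,F_2]$ fixes a point.

Otherwise the two generators of $F_1$ have non-empty fixed sets $Y_1,Y_2$, which are convex $F_2$-invariant subcomplexes. If they meet, then $F_1$ fixes a point. If not, they are at distance $d>0$. In a CAT$(-1)$ space, two geodesics with corresponding ends within distance $d+1$ come closer than $d$ once they are long enough. So the points of $Y_1$ within distance $d+1$ of $Y_2$ form a non-empty bounded $F_2$-invariant set, and $F_2$ fixes its centre.
\end{proof}

\section{A fixed point}\label{sec:fixed}

Fix a finitely generated group $A$. Let $\Sigma=\{a,b,s\}$ and $\FF=\Fr(\Sigma)$. A \emph{pair} $(W,H)$ consists of a quotient $W$ of $\FF$ and a subgroup $H\le W$. Its \emph{$n$-table} records which words of length at most $n$ are trivial in $W$, and which lie in $H$. A pair is determined by its tables.

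\subsection{An operation on pairs}

Starting from $(W,H)$, we build groups $W\le P\le C\le R\le W^+$ in four steps. We identify $W$ with $\iota(W)\le K(W)$.

\smallskip
\emph{Step 1.} Form the multiple HNN extension of $K(W)\times A$ with one stable letter for each coordinate $(v,i)$, conjugating $\iota(w)$ to the copy of $w$ in that coordinate. Let $P$ be the free product of this group with an infinite cyclic group $\langle u\rangle$.

\smallskip
\emph{Step 2.} Let
\[
C=\langle P,\tau\mid[\tau,h]=1\text{ for }h\in H\rangle=\Fr(P/H)\rtimes P,
\]
where $g\tau g^{-1}$ is the basis element indexed by $gH$. Let $C$ act on $Y=P/H\sqcup\{z\}$, with $P$ fixing $z$, and $\tau$ acting as the transposition of $z$ and the coset $H$. Let $H^+$ be the stabiliser of $z$ in $C$.

The group $C$ has a finite generating alphabet $\Sigma_C=\{c_1,\dots,c_m\}$ that does not depend on the pair. It consists of the coordinate copies of $\Sigma$, the generators of $A$, the stable letters from Step~1, $u$ and $\tau$. We also write $\iota\colon\FF\to\Fr(\Sigma_C)$ for the inclusion of the coordinate $*$.

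Number the Turing machines that print words in $\Sigma_C$. For the next step we need the following uniform version of the input to Higman's rope trick, proved in Appendix~\ref{appendix}.

\begin{proposition}\label{prop:machine}
There are a finitely presented group $J$, with solvable word problem and finite cohomological dimension, a constant $\lambda$, and words $l_{e,1},\dots,l_{e,2m+4}$ in $J$, computable from $e$ and generating a subgroup $L_e$, such that:
\begin{enumerate}
\item The sequence $(l_{e,i})_i$ is $\lambda$-efficient, by an algorithm uniform in $e$.
\item For any group $\Gamma$ generated by $\Sigma_C$, the assignment $l_{e,i}\mapsto c_i$ for $i\le m$, and $l_{e,i}\mapsto1$ for $i>m$, extends to a homomorphism $L_e\to\Gamma$ if and only if every word printed by machine $e$ is trivial in $\Gamma$.
\end{enumerate}
\end{proposition}

Call $(W,H)$ \emph{$e$-admissible} if every word printed by machine $e$ is trivial in $C$. The remaining steps apply to $e$-admissible pairs.

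\smallskip
\emph{Step 3.} Let $R=R(J,L_e,C)$, with stable letter renamed $s'$.

\smallskip
\emph{Step 4.} Fix once and for all an integer $q>12\lambda$. Let $W^+=R(\Fr(a,b),L,R)$ as in Example~\ref{ex:free}, with one element $l_i=b^ia^qb^{-i}$ for each generator of $R$.

\smallskip
The group $W^+$ is generated by $\Sigma$, so we obtain a pair
\[
\Phi_e(W,H)=(W^+,H^+).
\]
Substituting the formulas for the generators of $C$ in $R$, and of $R$ in $W^+$, gives a homomorphism $\kappa\colon\Fr(\Sigma_C)\to\FF$ inducing $C\le W^+$. It is computable from $e$ and does not depend on the pair. The endomorphism $f=\kappa\iota$ of $\FF$ induces the embedding $W\le W^+$.

\begin{lemma}\label{lem:presentation}
For each $e$ there is a finite set $\mathcal R\subset\FF$ such that, for every $e$-admissible pair, $W^+$ is presented on $\Sigma$ by the relators
\[
\mathcal R,\qquad \kappa(r)\ \ (r\text{ a relator of }A),\qquad f(w)\ \ (w=1\text{ in }W),\qquad[\kappa(\tau),f(h)]\ \ (h\in H).
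\]
The normal closure of $\mathcal R$ contains $\kappa(r)$ for every word $r$ printed by machine $e$.
\end{lemma}

\begin{proof}
The commutation, edge and conjugation relations in $P$ need only be imposed on generators. The stable letters then carry the relators $\iota(w)$ to all the other coordinates. So $C$ is presented by a fixed finite set, the relators of $A$, the $\iota(w)$, and the $[\tau,\iota(h)]$. Steps~3 and~4 add finitely many generators and relations. Eliminating all generators outside $\Sigma$ gives the first statement.

Now impose only the finitely many relations added in Step~3. The $c_i$ commute with $J$, so $l\mapsto l^{-1}s'ls'^{-1}$ is a homomorphism $L_e\to\langle\Sigma_C\rangle$ as in Proposition~\ref{prop:machine}(2). Hence the printed words are trivial.
\end{proof}

The next lemma says that $\Phi_e$ is a contraction.

\begin{lemma}\label{lem:contraction}
There is an algorithm, using the word problem of $A$ as an oracle, that takes $e$, $n\ge1$ and the $(n-1)$-table of an $e$-admissible pair, and returns the $n$-table of $(W^+,H^+)$. For each word $h$ that it places in $H^+$, it also returns a word $h^\circ$ in $\Sigma_C$ with $h=\kappa(h^\circ)$ in $W^+$. It halts even when the input table does not come from such a pair.
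\end{lemma}

\begin{proof}
Given a word of length $k$ in $P$, we perform Britton reductions using Lemma~\ref{lem:K}, treating $u$ as a stable letter with trivial associated subgroups. These never increase the length. So we can decide whether the word lies in $W$, and if so rewrite it as a word of length at most $k$ in $\Sigma$. The $3k$-table thus tells us whether it is trivial and whether it lies in $H$.

Given a word $g$ of length $k$ in $\Sigma_C$, let $\bar g$ be the result of deleting the letters $\tau^{\pm1}$. Then, freely,
\begin{equation}\label{eq:collect}
g=\Bigl(\prod_i g_i\tau^{\pm1}g_i^{-1}\Bigr)\bar g,
\end{equation}
where the $g_i$ are prefixes of $\bar g$. Whether $g$ is trivial, and whether it fixes $z$, depend only on which cosets $g_iH$ coincide and on whether $\bar g=1$. These are questions about subwords of $\bar g$, so the $3k$-table answers them.

Finally, take a word of length at most $n$ in $W^+$. Applying Lemma~\ref{lem:rope} twice, we decide whether it lies in $C$, and if so rewrite it in $\Sigma_C$. All words in $\Sigma_C$ that arise have length at most $4\lambda n/q$. So we only consult the table on words of length at most $12\lambda n/q<n$. Each reduction used above deletes edges or stable letters and obeys the stated length bounds, whatever answers the table gives. Hence the algorithm always halts.
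\end{proof}

\subsection{Choosing the machine}

To get a finite presentation, we would like the machine to print $[\tau,\iota(h)]$ for all $h$ in the subgroup of the fixed pair. But then the pairs approximating the fixed pair might not be admissible. We get around this by modifying $h$.

For a word $g$ in $\Sigma_C$ and $p\in\FF$, set
\[
\ell=|g|+1,\qquad x=u^\ell\iota(p)u^{-\ell},\qquad\gamma=\tau^{-1}x\tau x^{-1},\qquad g[p]=\gamma^{-1}\,g\bar g^{-1}\,\gamma\,\bar g.
\]

\begin{lemma}\label{lem:guard}
The relation $\iota(p)=1$ implies $g[p]=g$. On the other hand, for any pair $(W,H)$ with $p\ne1$ in $W$, and any word $g$, we have $g[p]\in H^+$.
\end{lemma}

\begin{proof}
The first statement is clear. Suppose $p\ne1$. By the normal form for free products, every word representing an element of $xH$ has at least $2\ell$ letters $u^{\pm1}$. So $xH$ differs from $H$ and from all the cosets $g_iH$ in \eqref{eq:collect}. Hence $\gamma$ sends $z$ to $xH$, and $g\bar g^{-1}$ fixes $xH$. Since $\bar g$ fixes $z$, so does $g[p]$.
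\end{proof}

Let $p_0=[a,l_1^{-1}sl_1s^{-1}]$, with $l_1$ as in Step~4. This word is non-trivial in $\FF$ and trivial in every $W^+$. Given any $e$, set $p_n=f^n(p_0)$. Let $\Delta_0$ be the unique $0$-table, and let $\Delta_n$ be the output of Lemma~\ref{lem:contraction} on $\Delta_{n-1}$. For $n\ge1$ and each word $h$ that $\Delta_n$ places in the subgroup, use the word $h^\circ$ from that run to define
\[
\hat h_n=\kappa\bigl(h^\circ[p_n]\bigr)\in\FF.
\]
At this point we do not claim that the $\Delta_n$ are the tables of any pair.

Suppose that $A$ has solvable word problem. Then the set consisting of the relators of $A$ and all the words $[\tau,\iota(\hat h_n)]$ is recursively enumerable, uniformly in $e$. By Kleene's recursion theorem \cite[Section~11.2]{Rogers}, there is an $e$ such that machine $e$ prints exactly the set associated to $e$. Fix this $e$. If $A$ does not have solvable word problem, fix instead a machine $e$ that prints nothing. In both cases:
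\begin{equation}\label{eq:admissible}
\text{a pair is $e$-admissible if its subgroup contains all the $\hat h_n$.}
\end{equation}

\begin{proposition}\label{prop:fixed}
There is a pair $(W,H)$ with $n$-table $\Delta_n$ for every $n$, such that $H$ contains all the $\hat h_n$ and $\Phi_e(W,H)=(W,H)$.
\end{proposition}

\begin{proof}
Let $(W_0,H_0)=(\FF,\FF)$ and $(W_{k+1},H_{k+1})=\Phi_e(W_k,H_k)$. We show by induction that $H_k$ contains all the $\hat h_n$, so that the next pair is defined, and that $(W_k,H_k)$ has $n$-table $\Delta_n$ for $n\le k$. This is clear for $k=0$. In particular $f$ induces an embedding $\FF\to W_1$. So $f$ is injective on $\FF$, and every $p_n$ is non-trivial in $\FF$.

Assume the statements up to $k$. The statement on tables for $k+1$ follows from Lemma~\ref{lem:contraction}. Consider a word $\hat h_n$. If $p_n\ne1$ in $W_k$, then $\hat h_n\in H_{k+1}$ by Lemma~\ref{lem:guard}.

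Suppose instead that $p_n=1$ in $W_k$. Then $n<k$, since otherwise $p_n$ would be the image of $p_{n-k}\ne1$ under the embedding $W_0\to W_k$. So $\Delta_{n-1}$ is the true $(n-1)$-table of $(W_k,H_k)$, and the run that produced $h^\circ$ is correct for this pair. By Lemma~\ref{lem:guard} we have $\hat h_n=\kappa(h^\circ)=h$ in $W_{k+1}$, and this lies in $H_{k+1}$. This completes the induction.

For each $n$, the $n$-tables of the $(W_k,H_k)$ are eventually constant. They therefore define a limit pair $(W,H)$, with tables $\Delta_n$, and $H$ contains all the $\hat h_n$. It is $e$-admissible by \eqref{eq:admissible}, and $\Phi_e(W,H)$ also has tables $\Delta_n$ by Lemma~\ref{lem:contraction}.
\end{proof}

\section{Oligomorphic actions}

We now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Example~\ref{ex:free} and Lemma~\ref{lem:P}, we may assume that $A$ is finitely generated. Let $(W,H)$ be the pair from Proposition~\ref{prop:fixed}. Since $W^+=W$, the map $f$ induces an injective endomorphism of $W$, and
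\[
f(W)\le K(W)\le P\le H\le C\le W,\qquad A\le P.
\]
Let $G=E\rtimes\Z$ be its ascending HNN extension.

\smallskip
(1) The group $G$ is of type $\FP_\infty$ by Proposition~\ref{prop:FP}. Let $X=W/H$. The group $C$ acts transitively on $Y=P/f(H)\sqcup\{z\}$, and the stabiliser of $z$ is $H^+=H$. So we may identify $Y$ with $C/H\subset X$. Define $j\colon X\to Y\setminus\{z\}$ by $j(wH)=f(w)f(H)$. By Step~2, $\tau$ centralises $f(H)$ and acts on $Y$ as the transposition of $j(z)$ and $z$. The point $uf(H)$ has trivial stabiliser in $f(W)$, because $\langle u\rangle$ is a free factor of $P$ complementary to a factor containing $f(W)$. Thus Proposition~\ref{prop:action} applies, and gives the action and its stabilisers.

\smallskip
(2) Suppose that $A$ has solvable word problem. We show that the surjection
\[
G_0=\langle\Sigma,t\mid\mathcal R,\ p_0,\ t\sigma t^{-1}=f(\sigma)\text{ for }\sigma\in\Sigma\rangle\longrightarrow G
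\]
is an isomorphism. Let $N$ be the kernel of $\FF\to G_0$. Then $f(N)\le N$, so $N$ contains every $p_n$. By Lemma~\ref{lem:presentation}, it also contains $\kappa(r)$ for each relator $r$ of $A$, and every $[\kappa(\tau),f(\hat h_n)]$. It suffices to prove the following by induction on $n$, for words $w,h$ of length at most $n$:
\begin{itemize}
\item if $w=1$ in $W$, then $w\in N$;
\item if $h\in H$, then $[\kappa(\tau),f(h)]\in N$.
\end{itemize}

The case $n=0$ is trivial. For $n\ge1$, let $W'$ be presented by the relators of $W$ of length at most $n-1$. Let $H'\le W'$ be generated by the words of length at most $n-1$ lying in $H$, together with all the $\hat h_k$ for all $k$. The quotient map $W'\to W$ sends $H'$ into $H$, so $(W',H')$ has $(n-1)$-table $\Delta_{n-1}$. It is $e$-admissible by \eqref{eq:admissible}. By Lemma~\ref{lem:presentation} and the induction hypothesis, every relator of $(W')^+$ lies in $N$; here it is enough to check the commutators on generators of $H'$.

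By Lemma~\ref{lem:contraction}, every relator of $W$ of length at most $n$ holds in $(W')^+$. This proves the first item. If $h\in H$ has length at most $n$, then the same lemma gives $h=\kappa(h^\circ)$ in $(W')^+$, hence modulo $N$. Since $f(p_n)\in N$, Lemma~\ref{lem:guard} gives $\kappa(h^\circ)=\hat h_n$ modulo $N$. Therefore $f(h)=f(\hat h_n)$ modulo $N$, which proves the second item. So $G$ is finitely presented, and by (1) it is of type $\F_\infty$.

\smallskip
(3) Suppose that $A$ has $\mathcal P$, and let $\widetilde H\le\FF$ be the preimage of $H$. Define $V_k=\FF/N_k$ by $N_0=1$ and by letting $V_{k+1}$ be the group in the pair $\Phi_e(V_k,\widetilde H/N_k)$. By induction and Lemma~\ref{lem:presentation},
\[
N_k\le N_{k+1}\le\ker(\FF\to W)\le\widetilde H,
\]
so these pairs are defined, and they are $e$-admissible by \eqref{eq:admissible}. By induction and Lemma~\ref{lem:contraction}, the $k$-table of $(V_k,\widetilde H/N_k)$ is $\Delta_k$. Hence $W$ is the direct limit of the surjections $V_0\to V_1\to\cdots$.

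Each $V_k$ has $\mathcal P$, by Lemma~\ref{lem:P}. A finitely presented subgroup of $E$ is conjugate into $W$, and its inclusion in $W$ lifts to some $V_k$. The lift is injective, so this subgroup has $\mathcal P$. Finally, every finite subgroup of $G$ lies in $E$, and if $F\le G$ then $E$ contains $[F,F]$, hence a copy of $F$. Since finite groups and $F$ are finitely presented, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Apply Theorem~\ref{thm:main} with $A=1$, and note that $[G,G]\le E$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wreath}]
The groups $B$ and $G$ are of type $\F_\infty$, and $G$ acts on each $S^n$ with finitely many orbits and stabilisers of type $\FP_\infty$. So $B\wr_SG$ is of type $\FP_\infty$ by \cite[Proposition~5.1]{BCK}, and finitely presented by \cite[Theorem~1.1]{Cornulier}. A copy of $F$ in $B\wr_SG$ cannot inject into $G$, so its commutator subgroup lies in $\bigoplus_SB$. Then $F$ embeds in a finite power of $B$, contradicting Lemma~\ref{lem:P}.
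\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BH}]
One direction is Theorem~\ref{thm:main}. Conversely, a group with an action of type $(\mathrm A_\infty)$ embeds in a finitely presented simple group \cite[Theorem~D]{BZ}, so its finitely generated subgroups have solvable word problem. The other properties pass to subgroups.
\end{proof}

\subsection{A question}

Our groups retain one feature of $F$: since $W$ contains $W\times W$, they have free abelian subgroups of every finite rank.

\begin{question}
Must a group with an action of type $(\mathrm A_\infty)$ on an infinite set contain $\Z^2$?
\end{question}

\appendix

\section{A uniform Higman embedding}\label{appendix}

We use the following consequence of a theorem of Birget, Ol'shanskii, Rips and Sapir \cite[Theorem~1.1]{BORS}: every finitely generated group with solvable word problem is an undistorted subgroup of a finitely presented group with a computable isoperimetric function, and hence with solvable word problem. We apply it to a single group, so we need no uniformity from it.

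\begin{proof}[Proof of Proposition~\ref{prop:machine}]
Let $r_{e,k}$ be the word printed by machine $e$ at step $k$, taken to be empty if nothing is printed. Let $U=\Fr(c_1,\dots,c_m,x,y)$ and
\[
D_e=\langle\, y^kxy^{-k}r_{e,k}\mid k\ge1\,\rangle\le U.
\]
Killing the $c_i$ sends these generators to the free family $y^kxy^{-k}$. So to decide whether a word lies in $D_e$, we express its image in this family, if possible, and compare the word with the corresponding product of generators. Hence the double $L_e=U*_{D_e}U'$ has solvable word problem, uniformly in $e$. Here $U'$ is a second copy of $U$, and we write $g\mapsto g'$ for the identification.

Let $l_{e,1},\dots,l_{e,2m+4}$ be the bases of $U$ and $U'$, starting with $c_1,\dots,c_m\in U$. The assignment in (2) sends the $k$th generator of $D_e$ to $r_{e,k}$ when it is read in $U$, and to $1$ when it is read in $U'$. This proves (2).

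Apply Example~\ref{ex:free}, with $q=1$, to the group $\bigoplus_eL_e$ generated by all the $l_{e,i}$. We obtain a finitely generated group $Q_0$ with solvable word problem. Lemma~\ref{lem:rope}, followed by projection onto $L_e$, gives $|l|_{L_e}\le|l|_{Q_0}$ for $l\in L_e$. Embed $Q_0$ without distortion in a finitely presented group $Q$ with solvable word problem. Then there is a constant $\lambda$ with
\[
|l|_{L_e}\le\lambda|l|_Q\qquad\text{for all $e$ and all }l\in L_e.
\]
Words for the $l_{e,i}$ in $Q$ are computable from $e$.

It remains to replace $Q$ by a group of finite cohomological dimension. Let $T$ be the free group on the generators of $Q$. Let $M\le T\times T$ be Mihailova's subgroup, consisting of the pairs with equal images in $Q$. It is generated by the diagonal and the pairs $(r,1)$, for $r$ a defining relator of $Q$. So it is finitely generated, and membership in it is decidable. Therefore
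\[
J=(T\times T)*_M(T\times T)
\]
is finitely presented, has solvable word problem, and has cohomological dimension at most~$3$. Generate it by the bases of the four copies of $T$. Projecting the first copy of $T\times T$ to its first coordinate, and the second copy to its second coordinate, defines a homomorphism $\rho\colon J\to Q$ that does not increase length.

For each basis element $g$ of $U$, choose words $\alpha(g),\beta(g)\in T$ representing $g,g'\in L_e\le Q$. The resulting homomorphism $(\alpha,\beta)\colon U\to T\times T$ sends $D_e$ into $M$. Using it to map $U$ into the first copy of $T\times T$, and $U'$ into the second, gives a homomorphism $L_e\to J$ that is computable from $e$. Its composite with $\rho$ is the inclusion $L_e\le Q$. Hence it is injective, and $|l|_{L_e}\le\lambda|l|_J$ for $l\in L_e$. Given a word of length $n$ in $J$, we can now compare it with all words of length at most $\lambda n$ in the $l_{e,i}$. This proves (1).
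\end{proof}

\end{document}
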